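\documentclass[11pt,letterpaper]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\renewcommand{\Pr}{\operatorname{\mathbb{P}}}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sfR}{\mathsf{R}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\range}{range}

\begin{document}

\title{Spectral hypergraph sparsification via low-entropy partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
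\maketitle

\begin{abstract}
Lee and, independently, Jambulapati, Liu, and Sidford (2022) showed that a weighted hypergraph with $n$ vertices and rank $D$ has a spectral $\e$-sparsifier with $O(\e^{-2}\log(D)\cdot n\log n)$ hyperedges. Both proofs rest on Talagrand's growth functionals. We give a short, self-contained proof whose main step is to choose partitions that minimize mean squared error plus a multiple of entropy. It yields the stronger bound $O(\e^{-2}n\log n)$. That bound was stated by Liu and Zhang (2026), but their derivation uses a chaining estimate to which we give a counterexample.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $H=(V,E,w)$ be a hypergraph with $n:=|V|\geq 2$ vertices and weights $w\in\R_+^E$. Its energy at a point $x\in\R^V$ is
\[
   Q_H(x):=\sum_{e\in E}w_eQ_e(x),\qquad\text{where}\quad Q_e(x):=\max_{i,j\in e}\,(x_i-x_j)^2 .
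\]
For a graph, $Q_H$ is the Laplacian quadratic form. Following Soma and Yoshida \cite{SY19}, who extended the definition of Spielman and Teng \cite{ST11}, we call $\tilde H=(V,\tilde E,\tilde w)$ a \emph{spectral $\e$-sparsifier} for $H$ when $\tilde E\subseteq E$ and
\begin{equation}\label{eq:sparsifier}
   |Q_H(x)-Q_{\tilde H}(x)|\leq\e\,Q_H(x),\qquad\forall x\in\R^V .
\end{equation}
Hyperedges with zero weight or fewer than two vertices carry no energy. We assume that there are none, and that $E\neq\emptyset$. In particular, the rank $D:=\max_{e\in E}|e|$ is at least $2$.

The first bound on $|\tilde E|$ was $O(\e^{-2}n^3)$ \cite{SY19}. It was followed by $O(\e^{-2}D^3n\log n)$ \cite{BST19}, by $nD(\e^{-1}\log n)^{O(1)}$ \cite{KKTY21a}, and by $O(\e^{-4}n(\log n)^3)$ \cite{KKTY21b}. Lee \cite{Lee23} and Jambulapati, Liu, and Sidford \cite{JLS23} then reached $O(\e^{-2}\log(D)\cdot n\log n)$. Our purpose is to give a simple proof of their theorem. The rank plays no role in the argument, so we obtain it in a stronger form.

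\begin{theorem}\label{thm:main}
Every weighted hypergraph $H$ on $n$ vertices has, for every $\e>0$, a spectral $\e$-sparsifier $\tilde H=(V,\tilde E,\tilde w)$ with
\[
   |\tilde E|\leq O\left(\frac{n\log n}{\e^2}\right).
\]
In particular, $|\tilde E|\leq O(\e^{-2}\log(D)\cdot n\log n)$.
\end{theorem}

The proof in \cite{Lee23} invokes the generic chaining bound, Talagrand's theorem on growth functionals \cite{Tal14}, and the dual Sudakov inequality. It then verifies the growth condition for a specially constructed quasimetric whose balls are approximately convex. The proof in \cite{JLS23} also goes through growth functionals. Our argument retains a sum over scales but uses none of these tools. Its estimates come from Jensen's inequality and Cauchy--Schwarz, and all citations below are for attribution only.

For cut sparsifiers, the bound of Theorem~\ref{thm:main} is due to Chen, Khanna, and Nagda \cite{CKN20}, and Lee asked whether it holds in the spectral setting. Liu and Zhang \cite{LZ26} recently stated that it does. Their short argument depends on an estimate for Talagrand's $\gamma_2$ functional \cite[Thm.~3 and Lem.~7]{LZ26} that is false as stated; see Remark~\ref{rem:gamma}. The inequality they deduce from it \cite[Prop.~8]{LZ26} is nevertheless true, being a case of Lemma~\ref{lem:main} below.

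\subsection{Random sampling and the entropy of a maximizer}

We keep the construction of \cite{Lee23} and change its analysis. Given a distribution $\mu$ on $E$, draw $e_1,\ldots,e_M$ independently from $\mu$, and let each draw of $e$ add $w_e/(M\mu_e)$ to $\tilde w_e$. The resulting hypergraph has at most $M$ hyperedges, and its energy
\begin{equation}\label{eq:sample}
   Q_{\tilde H}(x)=\frac1M\sum_{k=1}^M\frac{w_{e_k}}{\mu_{e_k}}Q_{e_k}(x)
\end{equation}
has mean $Q_H(x)$.

\paragraph{Importance sampling.}
As in \cite{SS11,BST19,KKTY21b}, the distribution $\mu$ comes from effective resistances in a graph on $V$. After symmetrization and a linear change of variables, the task is to bound
\[
   \E\max_{x\in T}\sum_{k=1}^M\sigma_kN_k(x)^2 .
\]
Here the $\sigma_k$ are random signs, $T$ lies in the Euclidean unit ball, and each $N_k(x)$ is a weighted maximum of the numbers $|\langle a,x\rangle|$. The vector $a$ ranges over a set $A$ of at most $n^2$ unit vectors, indexed by pairs of vertices. That one set $A$ serves for all $k$ is used in \cite{Lee23} and emphasized in \cite{LZ26}.

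\paragraph{Revealing the maximizer.}
Regard the maximizer as a random vector $X=X(\sigma)$, and reveal it gradually through finer and finer partitions of the cube of signs. The contribution of each step is controlled by the entropy revealed so far and by the variance that remains in the numbers $N_k(X)^2$. Studying a supremum through a random index goes back to Fernique \cite{Fer76}, and this step is a form of the information-theoretic chaining of Asadi, Abbe, and Verd\'u \cite{AAV18}.

At step $h$, we choose the refinement that minimizes
\[
   (\text{mean squared error in predicting }X)+4^{-h}\cdot(\text{entropy}).
\]
On every cell, $X$ is then subgaussian at scale $2^{-h}$, since splitting off a heavy tail would lower the objective. Moreover, entropy is paid for by decreases in the error, and these total at most $1$.

This objective is that of entropy-constrained quantization \cite{CLG89}. Decompositions of a measure into well-behaved pieces at a small cost in entropy appear in the pinning lemma \cite{Mon08,RT12} and in work of Austin \cite{Aus18} and Eldan \cite{Eld20}. Wang \cite{Wan26} obtains subgaussian pieces by splitting whenever a tail test fails. Selecting a chain by penalized minimization at each scale is in the spirit of van Handel's interpolation method \cite{vH18}.

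\paragraph{One union bound for all scales.}
Only $O(\log n)$ scales matter. A union bound over $A$ at each of them would cost $\log n\cdot\log|A|$ in total. But the variance of $N_k(X)^2$ can be bounded using only the vector $a\in A$ that attains the maximum in $N_k(X)$, and this vector is the same at every scale. We may therefore sum over scales first and take the union bound once. The cost becomes $\log n+\log|A|$.

\paragraph{Choosing conductances.}
The auxiliary graph is found by maximizing a determinant, which is Lee's reformulation of the balancing argument in \cite{KKTY21b}. As in the Kiefer--Wolfowitz theorem \cite{KW60}, a single directional derivative gives what is needed.

\subsection{Notation}

We write $a\lesssim b$ if $a\leq Cb$ for a universal constant $C$, and $t_+:=\max(t,0)$. The Euclidean norm is $\|\cdot\|$, and $B_2^n$ is its unit ball in $\R^n$. Logarithms are natural unless a base is shown. Throughout, $\sigma=(\sigma_1,\ldots,\sigma_M)$ is a uniformly random point of $\Omega:=\{-1,1\}^M$.

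\section{Extrema of Bernoulli processes}

\subsection{Background on entropy}

For a partition $\cP$ of $\Omega$, define
\[
   \Ent(\cP):=\sum_{C\in\cP}\Pr(C)\log\frac1{\Pr(C)},
\]
and let $\E[\,\cdot\mid\cP]$ denote averaging over the cells of $\cP$. A \emph{filtration} is a sequence of partitions $\cP_0=\{\Omega\},\cP_1,\cP_2,\ldots$, each of which refines (or equals) its predecessor. Given a filtration, we abbreviate $\E_h:=\E[\,\cdot\mid\cP_h]$.

\begin{lemma}\label{lem:chain}
Consider a filtration and a map $Y:\Omega\to\R^M$ such that $\E_hY=Y$ for all large $h$. Then
\[
   \E\langle\sigma,Y\rangle\leq\sum_{h\geq0}\Big(2\Ent(\cP_{h+1})\cdot\E\|Y-\E_hY\|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We begin with Chang's inequality (see \cite{IMR14}). For nonempty $C\subseteq\Omega$ and $u:=\E[\sigma\mid C]$, Jensen's inequality and $\cosh t\leq e^{t^2/2}$ give
\[
   e^{\|u\|^2}\leq\E\big[e^{\langle u,\sigma\rangle}\mid C\big]\leq\frac{\E e^{\langle u,\sigma\rangle}}{\Pr(C)}\leq\frac{e^{\|u\|^2/2}}{\Pr(C)} .
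\]
Thus $\|u\|^2\leq2\log(1/\Pr(C))$. Averaging over cells yields $\E\|\E_h\sigma\|^2\leq2\Ent(\cP_h)$.

Since $\E_0Y$ is constant and $\E\sigma=0$, we have
\[
   \E\langle\sigma,Y\rangle=\sum_{h\geq0}\E\langle\sigma,\E_{h+1}Y-\E_hY\rangle=\sum_{h\geq0}\E\langle\E_{h+1}\sigma,Y-\E_hY\rangle .
\]
Now apply Cauchy--Schwarz to each term.
\end{proof}

\subsection{Partitions with subgaussian cells}\label{sec:partitions}

Fix any map $X:\Omega\to B_2^n$, and put $\delta(\cP):=\E\|X-\E[X\mid\cP]\|^2$. Starting from $\cP_0:=\{\Omega\}$, for $h\geq1$ let $\cP_h$ minimize
\begin{equation}\label{eq:objective}
   \delta(\cP)+4^{-h}\Ent(\cP)
\end{equation}
over the finitely many refinements $\cP$ of $\cP_{h-1}$. Write $\delta_h:=\delta(\cP_h)$, so that $1\geq\delta_0\geq\delta_1\geq\cdots$. Because $\cP_h$ is itself a candidate for $\cP_{h+1}$,
\begin{equation}\label{eq:pay}
   \Ent(\cP_{h+1})-\Ent(\cP_h)\leq4^{h+1}(\delta_h-\delta_{h+1}).
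\end{equation}
For $a\in B_2^n$, denote the rescaled prediction error in direction $a$ by
\[
   Z_h(a):=2^h\langle a,X-\E_hX\rangle .
\]

\begin{lemma}\label{lem:subg}
For all $a\in B_2^n$ and $h\geq0$, we have $\E_h\exp\left(Z_h(a)^2/2\right)\leq e^2$.
\end{lemma}

\begin{proof}
For $h=0$ this follows from $|Z_0(a)|\leq2$. For $h\geq1$, fix a cell $C\in\cP_h$ and $s>0$. Let $S:=C\cap\{Z_h(a)\geq s\}$ and $q:=\Pr(S\mid C)$. We claim that $q\leq e^{1-s^2}$.

We may assume $q>0$, and $q<1$ holds because $Z_h(a)$ has mean zero on $C$. Form $\cP'$ from $\cP_h$ by splitting $C$ into $S$ and $C\setminus S$. By orthogonality of conditional expectations,
\[
   \delta(\cP_h)-\delta(\cP')=\E\big\|\E[X\mid\cP']-\E_hX\big\|^2
   \geq\Pr(S)\,\big\langle a,\E[X\mid S]-\E[X\mid C]\big\rangle^2\geq4^{-h}\Pr(S)\,s^2 .
\]
On the other hand, $(1-q)\log\frac1{1-q}\leq q$ gives
\[
   \Ent(\cP')-\Ent(\cP_h)=\Pr(C)\left(q\log\frac1q+(1-q)\log\frac1{1-q}\right)\leq\Pr(S)\log\frac eq .
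\]
As $\cP'$ refines $\cP_{h-1}$ and $\cP_h$ minimizes \eqref{eq:objective}, we get $s^2\leq\log(e/q)$, which is the claim.

Applying the claim to both $a$ and $-a$,
\[
   \E\big[e^{Z_h(a)^2/2}\mid C\big]=1+\int_0^\infty se^{s^2/2}\Pr\big(|Z_h(a)|\geq s\mid C\big)\,ds\leq1+2e\leq e^2 .\qedhere
\]
\end{proof}

Jensen's inequality now gives the first bound below, and summing it over an orthonormal basis gives the second:
\begin{equation}\label{eq:second}
   \E_h\big[Z_h(a)^2\big]\leq4,\qquad\delta_h\leq4n\cdot4^{-h}.
\end{equation}
Since $\delta$ takes finitely many values, $\delta_h=0$ for all large $h$. For such $h$ we have $\E_hX=X$ and $Z_h(a)=0$.

\subsection{Summing over scales}

We continue with the same $X$ and the same filtration. By \eqref{eq:second}, little error remains once $2^h$ exceeds $n$. We discount those scales using the weights
\[
   \theta_h:=\frac1{1+2^h/n},\qquad\Theta:=\sum_{h\geq0}\theta_h\leq\sum_{h\geq0}\min(1,n2^{-h})\leq\log_2n+3 .
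\]
The next lemma bounds the total entropy, and the one after it bounds the total error.

\begin{lemma}\label{lem:budget}
We have $\displaystyle\sum_{h\geq0}\frac{\Ent(\cP_{h+1})}{4^h\theta_h}\leq72$.
\end{lemma}

\begin{proof}
By \eqref{eq:pay} and $\Ent(\cP_0)=0$, we have $\Ent(\cP_{h+1})\leq\sum_{j\leq h}4^{j+1}(\delta_j-\delta_{j+1})$. The numbers $(4^h\theta_h)^{-1}=4^{-h}+2^{-h}/n$ at least halve at each step, so their sum over $h\geq j$ is at most $2(4^j\theta_j)^{-1}$. Exchanging the order of summation and using \eqref{eq:second}, the sum in the lemma is at most
\[
   8\sum_{j\geq0}\left(1+\frac{2^j}n\right)(\delta_j-\delta_{j+1})\leq8\delta_0+\frac8n\sum_{j\geq0}2^j\delta_j\leq8+32\sum_{j\geq0}2^{-j}=72 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:square}
For every finite nonempty $A\subseteq B_2^n$,
\[
   \E\max_{a\in A}\sum_{h\geq0}\theta_hZ_h(a)^2\leq24\log|A|+48\,\Theta .
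\]
\end{lemma}

\begin{proof}
Fix $a\in A$ and write $Z_h=Z_h(a)$. Define
\[
   \Delta_h:=\E_{h+1}Z_h=2^h\langle a,\E_{h+1}X-\E_hX\rangle,\qquad W(a):=\sum_{h\geq0}\theta_h\Delta_h^2 .
\]
Only finitely many $Z_h$ and $\Delta_h$ are nonzero. Since $Z_h=\Delta_h+\frac12Z_{h+1}$ and $\theta_h\leq2\theta_{h+1}$, the triangle inequality gives
\[
   \Big(\sum_h\theta_hZ_h^2\Big)^{1/2}\leq W(a)^{1/2}+\frac1{\sqrt2}\Big(\sum_h\theta_hZ_h^2\Big)^{1/2}.
\]
Hence $\sum_h\theta_hZ_h^2\leq12\,W(a)$, and it remains to bound $\E\max_aW(a)$.

Using $\theta_h\leq1$, Jensen's inequality twice, and Lemma~\ref{lem:subg},
\[
   \E_he^{\theta_h\Delta_h^2/2}\leq\big(\E_he^{\Delta_h^2/2}\big)^{\theta_h}\leq\big(\E_he^{Z_h^2/2}\big)^{\theta_h}\leq e^{2\theta_h}.
\]
The variables $\Delta_0,\ldots,\Delta_{h-1}$ are constant on the cells of $\cP_h$, so successive conditioning yields $\E e^{W(a)/2}\leq e^{2\Theta}$. Therefore
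\[
   \E\max_{a\in A}W(a)\leq2\log\sum_{a\in A}\E e^{W(a)/2}\leq2\log|A|+4\Theta .\qedhere
\]
\end{proof}

\subsection{Sums of squared seminorms}

Let $A\subseteq B_2^n$ be finite and nonempty, and consider seminorms
\begin{equation}\label{eq:norms}
   N_k(x)=\max_{a\in A}\,t_{k,a}|\langle a,x\rangle|,\qquad t_{k,a}\in[0,1],\quad k=1,\ldots,M .
\end{equation}

\begin{lemma}\label{lem:main}
For every nonempty compact $T\subseteq B_2^n$,
\[
   \E\max_{x\in T}\left|\sum_{k=1}^M\sigma_kN_k(x)^2\right|\lesssim\sqrt{\log(n|A|)}\cdot\max_{x\in T}\left(\sum_{k=1}^MN_k(x)^2\right)^{1/2}.
\]
\end{lemma}

\begin{proof}
Denote the maximum on the right by $\beta$. Adding $0$ to $T$ changes neither side. Once $0\in T$, the symmetry of $\sigma$ lets us drop the absolute value at the cost of a factor $2$.

For each $\sigma\in\Omega$, choose $X(\sigma)\in T$ maximizing $\sum_k\sigma_kN_k(x)^2$, and let $(\cP_h)$ be the filtration built from $X$ in Section~\ref{sec:partitions}. Put
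\[
   Y_k:=N_k(X)^2,\qquad v_h:=\E\|Y-\E_hY\|^2 .
\]
Then $\sum_kY_k\leq\beta^2$ everywhere, and we must bound $\E\langle\sigma,Y\rangle$. Let $a_k=a_k(\sigma)\in A$ attain the maximum in \eqref{eq:norms} at $x=X(\sigma)$.

\smallskip\noindent\textbf{The variance at one scale.}
Fix $h$ and a cell $C\in\cP_h$. Let $\sigma,\sigma'$ be independent uniform points of $C$, and use primes for quantities evaluated at $\sigma'$. The choice of $a_k$ gives $N_k(X)-N_k(X')\leq|\langle a_k,X-X'\rangle|$, and so
\[
   (Y_k-Y_k')_+\leq2N_k(X)\,|\langle a_k,X-X'\rangle| .
\]
As in the usual proof of the convex Poincar\'e inequality \cite[Ch.~3]{BLM13}, a one-sided bound suffices. Indeed, $Y_k-Y_k'$ is symmetric, so
\[
   \Var(Y_k\mid C)=\tfrac12\E\big[(Y_k-Y_k')^2\big]=\E\big[(Y_k-Y_k')_+^2\big]\leq4\E\big[Y_k\langle a_k,X-X'\rangle^2\big].
\]
Since $\E_hX$ is constant on $C$, we have $2^h\langle a,X-X'\rangle=Z_h(a)-Z_h'(a)$ for every $a$. Condition on $\sigma$, which fixes $a=a_k$. Then $Z_h'(a)$ has mean zero, and its second moment is at most $4$ by \eqref{eq:second}. Thus
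\[
   4^h\Var(Y_k\mid C)\leq4\E\big[Y_k\left(Z_h(a_k)^2+4\right)\mid C\big].
\]
Averaging over $C$ and summing over $k$, we obtain
\begin{equation}\label{eq:onescale}
   4^hv_h\leq4\E\sum_{k=1}^MY_k\left(Z_h(a_k)^2+4\right).
\end{equation}

\smallskip\noindent\textbf{Combining the scales.}
Neither $Y_k$ nor $a_k$ depends on $h$. Multiplying \eqref{eq:onescale} by $\theta_h$ and summing therefore gives
\begin{align*}
   \sum_{h\geq0}4^h\theta_hv_h
   &\leq4\E\sum_{k=1}^MY_k\Big(4\Theta+\sum_{h\geq0}\theta_hZ_h(a_k)^2\Big)\\
   &\leq4\beta^2\Big(4\Theta+\E\max_{a\in A}\sum_{h\geq0}\theta_hZ_h(a)^2\Big)\lesssim\beta^2\log(n|A|),
\end{align*}
where the last step is Lemma~\ref{lem:square}. For large $h$, the vector $X$ is constant on the cells of $\cP_h$, and hence so is $Y$. By Lemma~\ref{lem:chain}, Cauchy--Schwarz, and Lemma~\ref{lem:budget},
\[
   \E\langle\sigma,Y\rangle\leq\left(2\sum_{h\geq0}\frac{\Ent(\cP_{h+1})}{4^h\theta_h}\right)^{1/2}\left(\sum_{h\geq0}4^h\theta_hv_h\right)^{1/2}\lesssim\beta\sqrt{\log(n|A|)}\,.\qedhere
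\]
\end{proof}

\begin{remark}[Chaining in a single norm loses a logarithm]\label{rem:gamma}
This remark is not needed for Theorem~\ref{thm:main}. Each $N_k$ is $1$-Lipschitz for $\|x\|_A:=\max_{a\in A}|\langle a,x\rangle|$, so generic chaining bounds the expectation in Lemma~\ref{lem:main} by $O(\beta)\cdot\gamma_2(B_2^n,\|\cdot\|_A)$. Here
\[
   \gamma_2(B_2^n,\|\cdot\|_A):=\inf_{(\cA_h)}\sup_{x\in B_2^n}\sum_{h\geq0}2^{h/2}\diam_{\|\cdot\|_A}\cA_h(x),
\]
where $(\cA_h)$ ranges over nested partitions of $B_2^n$ with $|\cA_h|\leq2^{2^h}$, and $\cA_h(x)$ is the cell containing $x$. The warm-up argument in \cite{Lee23} bounds this functional by $O(\sqrt{\log n\cdot\log(2|A|)})$, while \cite[Lem.~7]{LZ26} asserts $O(\sqrt{\log(2|A|)})$. The latter bound fails already for the standard basis, where $\|\cdot\|_A=\|\cdot\|_\infty$.

To see this, let $m$ be a power of $2$. Divide the coordinates into groups of size $4^m$, with $4^j$ groups of type $j$ for $j=1,\ldots,m$. This takes $n\leq2\cdot16^m$ coordinates. Independently in each group, pick one coordinate uniformly and give it the value $2^{-j}/\sqrt m$, where $j$ is the type of the group. Setting all other coordinates to zero produces a random unit vector $\xi$.

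Two outcomes at $\ell_\infty$ distance less than $2^{-j}/\sqrt m$ agree on all groups of type $j$. So a set of diameter less than $2^{-j}/\sqrt m$ contains $\xi$ with probability at most $4^{-m4^j}$. Define $h$ by $2^h=m4^j$. A union bound over the cells of $\cA_h$ gives
\[
   \Pr\big(2^{h/2}\diam\cA_h(\xi)<1\big)\leq2^{m4^j}\cdot4^{-m4^j}\leq\tfrac12 .
\]
Summing expectations over these $m$ values of $h$ shows that $\gamma_2(B_2^n,\|\cdot\|_\infty)\geq m/2\gtrsim\log n$.

Passing to $\|\cdot\|_A$ allows a different $a\in A$ to be used at each scale. The proof of Lemma~\ref{lem:main} avoids this loss by keeping $a_k$ fixed.
\end{remark}

\section{Hypergraph sparsification}

Identify $\R^V$ with $\R^n$, with standard basis $\chi_1,\ldots,\chi_n$. Let $F:=\bigcup_{e\in E}\binom e2$. For $\{i,j\}\in F$ with $i<j$, put $b_{ij}:=\chi_i-\chi_j$, and let $U$ be the span of these vectors. Then $\dim U\leq n-1$, and each $Q_e(x)$ depends only on the orthogonal projection of $x$ onto $U$.

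\subsection{Sampling}

A graph $G=(V,F,c)$ with conductances $c\in\R_+^F$ has Laplacian $L:=\sum_{\{i,j\}\in F}c_{ij}b_{ij}b_{ij}^*$. Suppose for now that
\begin{equation}\label{eq:good}
   \range(L)=U\qquad\text{and}\qquad\langle x,Lx\rangle\leq Q_H(x),\quad\forall x\in\R^n .
\end{equation}
Let $L^+$ be the pseudoinverse of $L$, and let $L^{+/2}$ be its square root. The effective resistances $\sfR_{ij}:=\langle b_{ij},L^+b_{ij}\rangle$ are positive for $\{i,j\}\in F$, and we define
\[
   \sfR_{\max}(e):=\max_{\{i,j\}\in\binom e2}\sfR_{ij},\qquad
   \Lambda:=\sum_{e\in E}w_e\sfR_{\max}(e),\qquad
   \mu_e:=\frac{w_e\sfR_{\max}(e)}\Lambda .
\]
The passage from random signs to sampling is Rudelson's symmetrization argument \cite{Rud99}, applied as in \cite{Lee23}.

\begin{lemma}\label{lem:sampling}
There is a universal constant $C$ with the following property. If \eqref{eq:good} holds, $\e\in(0,1)$, and $M\geq C\e^{-2}\Lambda\log n$, then the hypergraph $\tilde H$ in \eqref{eq:sample} satisfies \eqref{eq:sparsifier} with probability at least $2/3$.
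\end{lemma}

\begin{proof}
Let $A$ consist of the unit vectors $a_{ij}:=L^{+/2}b_{ij}/\sqrt{\sfR_{ij}}$ for $\{i,j\}\in F$, so that $|A|\leq n^2$. The seminorms
\[
   N_e(y):=\max_{\{i,j\}\in\binom e2}\sqrt{\frac{\sfR_{ij}}{\sfR_{\max}(e)}}\;|\langle a_{ij},y\rangle|,\qquad e\in E,
\]
have the form \eqref{eq:norms}. Since $b_{ij}\in\range(L)$, we have $\sqrt{\sfR_{ij}}\,\langle a_{ij},L^{1/2}x\rangle=x_i-x_j$, and hence
\begin{equation}\label{eq:rewrite}
   \frac{w_e}{\mu_e}Q_e(x)=\Lambda\,N_e(L^{1/2}x)^2 .
\end{equation}
By \eqref{eq:good}, the set $K:=\{x\in U:Q_H(x)\leq1\}$ is compact and $T:=L^{1/2}K$ lies in $B_2^n$. Define the error
\[
   \Gamma:=\max_{x\in K}|Q_{\tilde H}(x)-Q_H(x)| .
\]

Let $\hat H$ be an independent copy of $\tilde H$, built from samples $\hat e_1,\ldots,\hat e_M$. As $Q_H(x)=\E Q_{\hat H}(x)$, Jensen's inequality and \eqref{eq:rewrite} give
\[
   \E\Gamma\leq\frac\Lambda M\E\max_{y\in T}\left|\sum_{k=1}^M\left(N_{e_k}(y)^2-N_{\hat e_k}(y)^2\right)\right|
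   \leq\frac{2\Lambda}M\E\max_{y\in T}\left|\sum_{k=1}^M\sigma_kN_{e_k}(y)^2\right| .
\]
For the second inequality, note that exchanging $e_k$ and $\hat e_k$ preserves the joint law of the samples. We may thus multiply the $k$th difference by an independent sign $\sigma_k$, and then use the triangle inequality.

By \eqref{eq:sample} and \eqref{eq:rewrite}, we have $\sum_kN_{e_k}(y)^2\leq\frac M\Lambda(1+\Gamma)$ for all $y\in T$. Apply Lemma~\ref{lem:main} conditionally on $e_1,\ldots,e_M$. For a universal constant $C_0$, it gives
\[
   \E\Gamma\leq C_0\sqrt{\frac{\Lambda\log n}M}\;\E\sqrt{1+\Gamma}\leq\frac\e4\left(1+\E\Gamma\right),
\]
provided that $C\geq16C_0^2$. Since $\Gamma$ takes finitely many values, we can rearrange to get $\E\Gamma\leq\e/3$. By Markov's inequality, $\Gamma\leq\e$ with probability at least $2/3$.

On this event, \eqref{eq:sparsifier} holds for $x\in U$, because both energies are $2$-homogeneous and $Q_H$ is positive on $U\setminus\{0\}$. Projecting onto $U$ extends it to all $x\in\R^n$.
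\end{proof}

\subsection{Choosing conductances}

It remains to find a graph $G$ for which $\Lambda$ is small.

\begin{lemma}\label{lem:conductances}
There are conductances $c\in\R_+^F$ such that \eqref{eq:good} holds and $\Lambda\leq n-1$.
\end{lemma}

\begin{proof}
Let $\cL$ be the set of Laplacians obtained by dividing the weight of each hyperedge among its pairs:
\[
   \cL:=\Bigg\{\sum_{e\in E}\sum_{\{i,j\}\in\binom e2}c_{ij}^e\,b_{ij}b_{ij}^*\ :\ c_{ij}^e\geq0,\ \ \sum_{\{i,j\}\in\binom e2}c_{ij}^e=w_e\ \text{ for all }e\in E\Bigg\}.
\]
This set is compact and convex. Every $L\in\cL$ has range contained in $U$, and satisfies $\langle x,Lx\rangle\leq Q_H(x)$ because an average is at most a maximum.

Choose $L\in\cL$ to maximize the determinant of the restriction $L|_U$. Dividing each weight evenly gives an operator that is positive definite on $U$, so the maximum is positive. Thus $\range(L)=U$, and \eqref{eq:good} holds.

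Now form $L'\in\cL$ by placing all of $w_e$ on a pair in $e$ whose resistance with respect to $L$ is $\sfR_{\max}(e)$. Then $\tr(L^+L')=\Lambda$. The segment from $L$ to $L'$ lies in $\cL$, so maximality gives
\[
   0\geq\frac d{dt}\Big|_{t=0}\log\det\Big(\big(L+t(L'-L)\big)\big|_U\Big)=\tr\big(L^+(L'-L)\big)=\Lambda-\dim U .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\e\geq1$, the hypergraph with no hyperedges satisfies \eqref{eq:sparsifier}. For $\e<1$, take the conductances from Lemma~\ref{lem:conductances} and apply Lemma~\ref{lem:sampling} with $M=\lceil C\e^{-2}n\log n\rceil$. The last assertion of the theorem follows because $D\geq2$.
\end{proof}

\end{document}
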